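\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{mainclaim}[thm]{Main Claim}
\newtheorem{mainlem}[thm]{Main Lemma}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}

\newcommand{\re}{{\upharpoonright}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\cof}{{\mathrm{cof}}}
\newcommand{\cf}{{\mathrm{cf}}}
\newcommand{\sub}{\subseteq}
\newcommand{\sem}{\setminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title{Q-sets and the ultrafilter number at $\omega_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
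\noindent The ultrafilter number $\uu(\kappa)$ is the least size of a base of a uniform
ultrafilter on $\kappa$. Kunen asked whether $\uu(\omega_1)$ can be smaller than $2^{\aleph_1}$.
We prove in ZFC that $\uu(\omega_n)=2^{\aleph_n}$ whenever $n\geq 1$ and
$2^{\aleph_n}<\aleph_\omega$, with one possible exception: $n=1$,
$2^{\aleph_0}=2^{\aleph_1}=\aleph_3$, and there is no Q-set.
\end{abstract}


\section{Introduction}

An ultrafilter on $\kappa$ is {\em uniform} if all its members have size $\kappa$, and the
{\em ultrafilter number} $\uu(\kappa)$ is the least size of a base of such an ultrafilter.
One always has $\kappa^+\leq\uu(\kappa)\leq 2^\kappa$. Recall also that an uncountable set of reals
is a {\em Q-set} if each of its subsets is the trace of a $G_\delta$ set. Q-sets exist under
MA$+\neg$CH~\cite{MS}; see Brendle~\cite{Br} for more on their construction.
A Q-set describes all subsets of $\omega_1$ by means of $\cc$ many codes, and so yields $2^{\aleph_1}=\cc$.
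A base of an ultrafilter only has to decide these subsets, and no such counting applies to it.
An old question of Kunen (see~\cite{RS2}) asks whether $\uu(\omega_1)<2^{\aleph_1}$ is consistent.

The inequality $\uu(\kappa)<2^\kappa$ is well known to be consistent for $\kappa=\omega$. Relative to large cardinals, it is also
consistent for supercompact $\kappa$~\cite{GS,BFFM}, and Raghavan and Shelah~\cite{RS2} obtained it for
$\kappa=\cc$ and for $\kappa=\aleph_{\omega+1}$. As far as we know, the problem has remained open at every
$\omega_n$ with $n\geq 1$. We show that at these cardinals there is an obstruction in ZFC.
Below, $\cof([\lambda]^{\kappa})$ is the cofinality of $[\lambda]^\kappa$ under inclusion.

\begin{theorem}
Let $1\leq n<\omega$, and let $\lambda\geq\uu(\omega_n)$ be a cardinal such that
$\cof([\lambda]^{\aleph_n})=\lambda$. If $\lambda\geq\aleph_3$, or if there is a Q-set, then
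$2^{\aleph_n}\leq\lambda$.
\end{theorem}

The hypothesis on the cofinality holds automatically when $\aleph_n<\lambda<\aleph_\omega$. This leads to:

\begin{corollary}
Assume $1\leq n<\omega$ and $\uu(\omega_n)<\aleph_\omega$. Then $\uu(\omega_n)=2^{\aleph_n}$, unless
$n=1$, $\uu(\omega_1)=\aleph_2$, $\cc=2^{\aleph_1}=\aleph_3$, and there is no Q-set.
\end{corollary}

Thus, for values below $\aleph_\omega$, Kunen's problem has a negative answer at all $\omega_n$ with $n\geq2$,
and at $\omega_1$ a single constellation is left. The theorem also applies to larger values.
If $0^\sharp$ does not exist, Jensen's covering lemma gives $\cof([\lambda]^{\aleph_n})=\lambda$ whenever
$\cf(\lambda)>\omega_n$. In that case $2^{\aleph_n}\leq\uu(\omega_n)^+$, and $\uu(\omega_n)<2^{\aleph_n}$ requires that
$\uu(\omega_n)$ be $\aleph_2$ or have cofinality at most $\omega_n$.
We do not settle Kunen's question completely: we do not know whether
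$\uu(\omega_1)=\aleph_2<2^{\aleph_1}=\aleph_3$ is consistent, nor whether $\uu(\omega_1)$ can be, say, $\aleph_{\omega_1}$.

The heart of the proof is the inequality $\cc\leq\lambda$. A small ultrafilter base turns out to prevent
any real from coding uncountably many reals each of which is new over the preceding ones
(Lemma~\ref{code-lem}). A Q-set provides exactly such a coding. When there is no Q-set but $\cc>\lambda\geq\aleph_3$,
we produce one instance of this coding by pressing down on $\omega_4$ and then computing parities.
The passage from $\cc$ to $2^{\aleph_n}$ is a separate argument about trees. Covering the initial segments
of a set by a small tree goes back to the work of Jech and Prikry~\cite{JP} on dominating families in $\omega^{\omega_1}$.
Other borrowed ideas are credited where they occur.


\section{Proof of the Theorem}

Let $\mu$ be an infinite regular cardinal and $\kappa=\mu^+$. We call a uniform ultrafilter $\U$ on $\kappa$
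\begin{itemize}
\item {\em regular} if there are $F_\gamma\in[\kappa]^{<\mu}$, $\gamma<\kappa$, such that
   $\{\gamma:\alpha\in F_\gamma\}\in\U$ for all $\alpha<\kappa$ (the usual term is $(\mu,\mu^+)$-regular),
\item {\em weakly normal} if every function which is regressive on a set in $\U$ is bounded below $\kappa$ on a set in $\U$.
\end{itemize}
We rely on three published results.
\begin{itemize}
\item[(A)] (Kanamori~\cite{Ka}) If $\U$ is not regular, then among the functions $\kappa\to\kappa$ which are unbounded
   on every set in $\U$ there is a least one modulo $\U$. The image of $\U$ under this function is uniform and weakly normal.
\item[(B)] (Kunen and Prikry~\cite{KP}) Every uniform ultrafilter on $\kappa$ has an image which is a uniform ultrafilter on $\mu$.
\item[(C)] (Shelah~\cite[Section 4]{Sh}) The ordinals of cofinality $\omega_1$ form a set in the approachability ideal $I[\omega_4]$.
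   That is, there are a sequence $(a_\zeta:\zeta<\omega_4)$ and a club $D\sub\omega_4$ such that every $\xi\in D$ of cofinality $\omega_1$
   has a cofinal subset of order type $\omega_1$ whose proper initial segments all lie in $\{a_\zeta:\zeta<\xi\}$.
\end{itemize}
The image of a base is a base of the image ultrafilter. In particular, (B) gives $\uu(\mu)\leq\uu(\kappa)$.

Assume $\lambda\geq\uu(\kappa)$ and $\cof([\lambda]^\kappa)=\lambda$. By (A), we may fix a uniform ultrafilter $\U$ on $\kappa$
which has a base of size at most $\lambda$ and is regular or weakly normal. Let $\chi$ be a large regular cardinal.
Say that $M\prec H(\chi)$ is {\em good} if
\begin{itemize}
\item $|M|=\lambda$, $\lambda+1\sub M$ and $\U\in M$,
\item every subset of $M$ of size at most $\kappa$ is included in an element of $M$ of size at most $\kappa$.
\end{itemize}
Any $\lambda$ many elements of $H(\chi)$ lie in a good model: take the union of a suitable $\in$-chain of length $\kappa^+$.
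If $M$ is good, every element of $M$ of size at most $\lambda$ is a subset of $M$, and so $\U\cap M$ is a base of $\U$.

Notice that a weakly normal $\U$ contains every club $C$, since $\gamma\mapsto\sup(C\cap\gamma)$ is regressive off $C\cup\{0\}$
and unbounded on every unbounded set. Taking the closure of a set in $\U\cap M$ included in $C$, we see that in this case
{\em every club includes a club from $M$}.

We begin with the step from $2^\mu$ to $2^\kappa$.

\begin{lem} \label{step-lem}
If $2^\mu\leq\lambda$, then $2^\kappa\leq\lambda$.
\end{lem}

\begin{proof}
Suppose $2^\mu\leq\lambda<2^\kappa$, and let $M$ be good. Then $2^{<\kappa}\sub M$. Hence for each $y\in2^\kappa$ there is a sequence
$(t_\alpha:\alpha<\kappa)\in M$ of elements of $2^{<\kappa}$ in which all proper initial segments of $y$ occur.

We first check that $\U$ is regular. If not, it is weakly normal. By the remark on clubs, every function $\kappa\to\kappa$
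is then dominated by one from $M$. Apply this to a function sending $\gamma$ to an index of $y\re\gamma$. It follows that
each $y$ is a branch through a tree from $M$ whose levels have size at most $\mu$. One of these trees has at least $\kappa^+$ cofinal branches,
so there are $\kappa^+$ many eventually different functions $\kappa\to\mu$. Now we argue as in~\cite{BK}.
One of these functions, $f$, has $\kappa$ many others, $f_\alpha$ $(\alpha<\kappa)$, below it modulo $\U$. The sets
\[ F_\gamma=\{\alpha: f_\alpha(\gamma)<f(\gamma)\mbox{ and } f_\alpha(\gamma)\neq f_\beta(\gamma)\mbox{ for all }\beta<\alpha\} \]
show that $\U$ is regular after all.

So let $(F_\gamma:\gamma<\kappa)\in M$ witness regularity. We reach a contradiction by proving that every $y\in2^\kappa$ belongs to $M$.
Take $(t_\alpha:\alpha<\kappa)$ as above and put $T_\gamma=\{t_\alpha:\alpha\in F_\gamma\}$. Let $\varphi(\gamma)$ be the least $\xi$ such that
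no member of $T_\gamma$ extends $y\re(\xi+1)$. There are $U\in\U\cap M$ and $\eps\in 2$ with $y(\varphi(\gamma))=\eps$ for all $\gamma\in U$.

Say that two sequences {\em split at} $\xi$ if they agree below $\xi$ and are defined and different at $\xi$.
If $\cf(\delta)=\mu$, then $y\re\delta\in T_\gamma$ for some $\gamma\in U$. As $|T_\gamma|<\mu$, the places at which members of $T_\gamma$
split from $y\re\delta$ are bounded below $\delta$. By Fodor's lemma, one strict bound $\alpha$ works for unboundedly many $\delta$.
Let $W$ be the set of all $t\supseteq y\re\alpha$ for which there is $\gamma\in U$ such that $t\in T_\gamma$ and no member of $T_\gamma$
splits from $t$ at any $\xi\geq\alpha$. Then $W\in M$, and $W$ contains arbitrarily long initial segments of $y$.

Suppose $t\in W$, with witness $\gamma$, and $y$ splits from $t$ at $\xi$. Then $\xi\geq\alpha$, so $\varphi(\gamma)=\xi$, and therefore $y(\xi)=\eps$.
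It follows that, for all $\xi<\kappa$,
\[ y(\xi)=\eps \iff \mbox{some member of $W$ extends } (y\re\xi)^\frown\eps. \]
This defines $y$ by recursion from $W$ and $\eps$. Thus $y\in M$.
\end{proof}

From now on, until the final paragraph, $\kappa=\omega_1$. Our goal is $\cc\leq\lambda$. Note that $\lambda\geq\aleph_2$, and that every countable subset
of a good model $M$ is included in a countable element of $M$. Since $\omega_1$ is not measurable, $M$ also contains a function
$\pi:\omega_1\to\omega$ which is unbounded on every set in $\U$. We agree that $\max\emptyset=0$.

\begin{lem} \label{bound-lem}
Let $M$ be good.

{\rm (i)} Every club in $\omega_1$ includes a club from $M$.

{\rm (ii)} For every $g:\omega_1\to\omega$ there are $h:\omega_1\to\omega$ in $M$ and $d\in\omega^\omega$ (not necessarily in $M$)
such that $g(\alpha)\leq d(h(\alpha))$ for all $\alpha$.
\end{lem}

\begin{proof}
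Consider the following statement, which is weaker than (ii) for all good models.
\begin{itemize}
\item[$(*)$] For every good $M$, every $g:\omega_1\to\omega$ is bounded on an uncountable set from $M$.
\end{itemize}
We first derive (i) from $(*)$, using a descending sequence of clubs (cf.~\cite{RS1}). If (i) fails then, by elementarity,
the club filter has no base of size at most $\lambda$. So we can choose good models $M_0\sub M_1\sub\cdots$ and clubs $C_0\supseteq C_1\supseteq\cdots$
such that $C_k\in M_k$ and $C_{k+1}$ includes no club from $M_k$. For each $\gamma$, the sequence $(\sup(C_k\cap\gamma):k\in\omega)$
is constant from some index $g(\gamma)$ on. Let $g\leq k$ on an uncountable $S\in M_0$. Then the closure of
$\{\sup(C_k\cap\gamma):\gamma\in S,\ \gamma>\min C_{k+1}\}$ is a club from $M_k$ included in $C_{k+1}$, a contradiction.

\medskip

{\em Case 1: $\lambda$ is smaller than the dominating number $\dd$.}
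Given at most $\aleph_1$ many functions $G:\omega_1\to\omega$, there is $d\in\omega^\omega$ such that $G\leq d\circ\pi$ modulo $\U$ for each of them.
This is Ketonen's argument~\cite{Ke}. For each given $G$ and each $U\in\U\cap M$, let
\[ d_{G,U}(k)=\min\{G(\gamma):\gamma\in U,\ \pi(\gamma)\geq k\}. \]
Choose an increasing $d$ which is dominated by no $d_{G,U}$. Then the set $\{\gamma:G(\gamma)\leq d(\pi(\gamma))\}$ meets every member of $\U\cap M$
and so belongs to $\U$.

Fix injections $e_\gamma:\gamma\to\omega$ and apply this to the functions $\gamma\mapsto e_\gamma(\alpha)$, $\alpha<\omega_1$
(with value $0$ for $\gamma\leq\alpha$). The finite sets $\{\alpha<\gamma:e_\gamma(\alpha)\leq d(\pi(\gamma))\}$ show that $\U$ is regular.
Let $(F_\gamma:\gamma<\omega_1)\in M$ witness regularity. Given $g$, a second application yields $d\in\omega^\omega$ and $U\in\U\cap M$ such that
$\max g[F_\gamma]\leq d(\pi(\gamma))$ for $\gamma\in U$. Put $h(\alpha)=\pi(\gamma)$, where $\gamma\in U$ is least with $\alpha\in F_\gamma$.
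This proves (ii), and with it $(*)$ and (i).

\medskip

{\em Case 2: $\dd\leq\lambda$.}
Now every function from a countable ordinal to $\omega$ is dominated everywhere by one from $M$. So, given $g:\omega_1\to\omega$, there is a sequence
$(d_\xi:\xi<\omega_1)\in M$ of functions $\omega_1\to\omega$ such that for each $\delta<\omega_1$ some $d_\xi$ dominates $g$ on $\delta$.

Suppose first that $\U$ is regular, with witness $(F_\gamma:\gamma<\omega_1)\in M$. We prove $(*)$.
Let $N(\gamma)=\max\{d_\xi(\alpha):\xi,\alpha\in F_\gamma\}$. Then $N\in M$, and for each $\delta$,
\[ A_\delta=\{\gamma:\delta\in F_\gamma\mbox{ and } g\leq N(\gamma)\mbox{ on }F_\gamma\cap\delta\}\in\U. \]
Let $\varphi(\gamma)$ be the least $\alpha\in F_\gamma$ with $g(\alpha)>N(\gamma)$, if there is one. Splitting $\omega_1$ into two stationary sets in $M$,
we find a stationary $Y\in M$ and $U\in\U\cap M$ such that $\varphi$ takes no value in $Y$ on $U$.
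For $\delta\in Y$ pick $\gamma_\delta\in U\cap A_\delta$. By Fodor's lemma, $(F_{\gamma_\delta}\cap\delta,N(\gamma_\delta))$ has a fixed value $(a,k)$
for stationarily many $\delta\in Y$. In particular $g\leq k$ on $a$. The set
\[ S=\{\delta\in Y:\exists\gamma\in U\ (\delta\in F_\gamma,\ F_\gamma\cap\delta=a,\ N(\gamma)=k)\} \]
is stationary and belongs to $M$. If $\delta\in S$, with witness $\gamma$, and $g(\delta)>k$, then $\varphi(\gamma)=\delta\in Y$, which is impossible.
So $g\leq k$ on $S$, and $(*)$ holds.

Hence (i) is true if $\U$ is regular. We already know it if $\U$ is weakly normal. It remains to prove (ii).
By (i), there is $b:\omega_1\to\omega_1$ in $M$ such that, for each $\gamma$, some $d_\xi$ with $\xi<b(\gamma)$ dominates $g$ on $\gamma$.
Choose in $M$ a sequence of functions $h_\gamma:\gamma\to\omega$ such that $h_\gamma$ dominates each $d_\xi\re\gamma$, $\xi<b(\gamma)$, at all but finitely many places.
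Then $E_\gamma=\{\alpha<\gamma:g(\alpha)>h_\gamma(\alpha)\}$ is finite.

There are an uncountable $S\in M$ and $h':\omega_1\to\omega$ in $M$ such that $g\leq h'$ on $\bigcup_{\gamma\in S}E_\gamma$.
Indeed, if $\U$ is regular, apply $(*)$ to $\gamma\mapsto\max g[E_\gamma]$ and let $h'$ be constant. If $\U$ is weakly normal, bound
$\gamma\mapsto\max E_\gamma$ on a set $S\in\U\cap M$ and let $h'$ be a suitable $d_\xi$.
Put $h(\alpha)=\max\{h'(\alpha),h_\gamma(\alpha)\}$, where $\gamma$ is the least element of $S$ above $\alpha$. Then $h\in M$ and $g\leq h$,
so (ii) holds with the identity for $d$.
\end{proof}

\begin{cor} \label{subset-cor}
Let $M$ be good.

{\rm (i)} Every uncountable $Y\sub M$ has a subset of size $\aleph_1$ which belongs to $M$.

{\rm (ii)} Every $c:\omega\to2$ is constant on an infinite set from $M$.
\end{cor}

\begin{proof}
(i) Shrinking $Y$ to size $\aleph_1$ and covering it, we may assume $Y\sub\omega_1$. By Lemma~\ref{bound-lem} (i), $M$ contains a family
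$(\alpha_{i,k}:i<\omega_1,k\in\omega)$ such that the sets $\{\alpha_{i,k}:k\in\omega\}$ are pairwise disjoint and all meet $Y$.
Choose $g(i)$ with $\alpha_{i,g(i)}\in Y$. By Lemma~\ref{bound-lem} (ii), $g$ is bounded on an uncountable $S\in M$.
Copying $\U$ to $S$ by a bijection from $M$, we obtain an uncountable $S'\sub S$ in $M$ on which $g$ has a constant value $k$.
The set $\{\alpha_{i,k}:i\in S'\}$ is as desired.

(ii) The function $c\circ\pi$ is constant on some $U\in\U\cap M$. Take $\pi[U]$.
\end{proof}

We will mostly apply (i) as follows. If an element $x_i\in M$ is chosen for each $i$ in an uncountable set $I\sub M$, then
$(x_i:i\in J)\in M$ for some $J\sub I$ of size $\aleph_1$.

Next we make precise what we mean by coding. An {\em array} over $M$ is a function $Z$ into $\omega$ whose domain belongs to $M$;
the function itself need not be in $M$. An array with countable domain is a {\em real}. Let $M\la Z\ra$ be the set of all reals $f(Z\re S)$, where
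$S,S'\in M$ are countable, $S$ is included in the domain of $Z$, and $f:\omega^S\to\omega^{S'}$ is a Borel function in $M$.
Finitely many arrays are regarded as one, by taking their disjoint union. Clearly $|M\la Z\ra|\leq\lambda$, the set $M\la Z\ra$ grows with $M$ and $Z$, and
$M\la Z,y\ra=M\la Z\ra$ for $y\in M\la Z\ra$.

Let $I,S\in M$, where $I\sub\omega_2$ and $S$ is countable. We view a sequence $(y_i:i\in I)$ of elements of $2^S$ as an array with domain $I\times S$.
It is {\em free over} $(M,Z)$ if
\[ y_j\notin M\la Z,(y_i:i\in I\cap j)\ra\quad\mbox{for all } j\in I. \]
If $Z$ is empty we say {\em free over $M$}. When $\cc>\lambda$, sequences in $2^\omega$ of length $\omega_2$ which are free over $M$
can be chosen by recursion, simply by counting.

\begin{lem} \label{code-lem}
Assume $M$ is good, $(y_i:i\in I)$ is free over $(M,Z)$, and $w$ is a real. Then $y_i\in M\la Z,w\ra$ for only countably many $i$.
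\end{lem}

\begin{proof}
Suppose not. Let $y_i\in2^S$, and let $P$ be the Polish space of all functions from the domain of $w$ to $\omega$.
By Corollary~\ref{subset-cor} (i), there are $J\sub I$ of order type $\omega_1$ and a sequence $((S_j,f_j):j\in J)\in M$ such that $S_j$ is countable,
$f_j:\omega^{S_j}\times P\to\omega^S$ is Borel, and $y_j=f_j(Z\re S_j,w)$.
In $M$, choose a sequence of closed sets $C_j\sub\omega^{S_j}\times P\times\omega^S\times\omega^\omega$ such that $C_j$ projects onto the graph of $f_j$.
Pick $u_j$ with $(Z\re S_j,w,y_j,u_j)\in C_j$. By Lemma~\ref{bound-lem} (ii), there are $h:J\times\omega\to\omega$ in $M$ and $d\in\omega^\omega$
such that $u_j(k)\leq d(h(j,k))$ for all $j,k$. Let
\[ K_j=\{(z,v,y,e):\exists u\ [(z,v,y,u)\in C_j\mbox{ and }\forall k\ u(k)\leq e(h(j,k))]\}, \]
where $e$ ranges over $\omega^\omega$. Then $(K_j:j\in J)\in M$, and $(z,v,y,e)\in K_j$ implies $y=f_j(z,v)$.
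Moreover $K_j$ is closed: along a convergent sequence in $K_j$ the coordinates $e$ are pointwise bounded, so the witnesses $u$ stay in a compact set,
and a limit of a subsequence of them is a witness for the limit point.

Thus the sets $E_j=\{(v,e):(Z\re S_j,v,y_j,e)\in K_j\}$ are closed in $P\times\omega^\omega$, and all of them contain $(w,d)$.
A decreasing $\omega_1$-sequence of closed sets in a Polish space is eventually constant. Hence there is $j\in J$ such that
$E=\bigcap_{i\in J\cap j}E_i$ is included in $E_j$. Since $E$ is nonempty, we get for all $s\in S$
\[ y_j(s)=1\iff \exists (v,e)\in E\ \ f_j(Z\re S_j,v)(s)=1. \]
Let $x$ be the real consisting of $Z\re\bigcup\{S_i:i\in J,\ i\leq j\}$ and $(y_i:i\in J\cap j)$. The right-hand side has the form $x\in A_s$,
where $(A_s:s\in S)$ is a family of analytic sets which belongs to $M$. In $M$, write each $A_s$ as a decreasing intersection of Borel sets
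$A^\alpha_s$, $\alpha<\omega_1$. For large enough $\alpha$ we have $y_j(s)=1\iff x\in A_s^\alpha$ for all $s\in S$.
So $y_j\in M\la x\ra$, contrary to freeness.
\end{proof}

This already settles the case in which there is a Q-set.

\begin{cor} \label{Q-cor}
If there is a Q-set, then $\cc\leq\lambda$.
\end{cor}

\begin{proof}
Let $M$ be good. Uncountable subsets of Q-sets are Q-sets, so $M$ contains a one-to-one enumeration $(x_{i,k}:i<\omega_1,k\in\omega)$ of a Q-set.
If $\cc>\lambda$, take a sequence $(y_i:i<\omega_1)$ in $2^\omega$ which is free over $M$. Let $w$ code a $G_\delta$ set which contains $x_{i,k}$ exactly when $y_i(k)=1$.
Then $y_i\in M\la w\ra$ for all $i$, contradicting Lemma~\ref{code-lem}.
\end{proof}

For the other case we need to know that a new real can be formed by reading just one bit from each of countably many members of a free sequence.

\begin{cor} \label{slice-cor}
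Assume $M$ is good and $(r_\nu:\nu<\omega_1)$ is a sequence in $2^\omega$ which is free over $(M,Z)$. Then
$(r_\rho(p):\rho<\nu)\notin M\la Z\ra$ for some $p\in\omega$ and $\nu<\omega_1$.
\end{cor}

\begin{proof}
Suppose not. Fix $p$, choose for each $\nu$ a witness to $(r_\rho(p):\rho<\nu)\in M\la Z\ra$, and apply Corollary~\ref{subset-cor} (i).
Since uncountably many initial segments cover the whole sequence, we obtain $q_p=((S_{p,\rho},f_{p,\rho}):\rho<\omega_1)\in M$, where
$S_{p,\rho}$ is a countable subset of the domain of $Z$, $f_{p,\rho}$ is a Borel function into $2$, and $r_\rho(p)=f_{p,\rho}(Z\re S_{p,\rho})$.
There is a sequence $(q'_k:k\in\omega)\in M$ of objects of this form in which all $q_p$ occur, say $q_p=q'_{w(p)}$.
To compute $r_\rho(p)$ from $Z$ and $w$, apply the $\rho$-th entry of $q'_{w(p)}$ to $Z$. For fixed $\rho$, this describes a Borel function in $M$
which uses only countably much of $Z$. So all $r_\rho$ lie in $M\la Z,w\ra$, contradicting Lemma~\ref{code-lem}.
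\end{proof}

\begin{mainlem} \label{main-lem}
If $\lambda\geq\aleph_3$, then $\cc\leq\lambda$.
\end{mainlem}

\begin{proof}
Assume $\cc>\lambda\geq\aleph_3$. Let $(a_\zeta:\zeta<\omega_4)$ and $D$ be as in (C). By recursion on $\beta<\omega_4$, choose a continuous increasing chain
of models $M_\beta\prec H(\chi)$ of size $\lambda$, bijections $b_\beta:\lambda\to M_\beta$, and functions $R^\beta:\omega_2\times\omega\to2$ such that
\begin{itemize}
\item $M_0$ and all $M_{\beta+1}$ are good, and $(a_\zeta:\zeta<\omega_4)\in M_0$,
\item $(R^\beta(i,\cdot):i<\omega_2)$ is free over $M_\beta$,
\item $\beta$, $R^\beta$ and $(b_\alpha:\alpha\leq\beta)$ belong to $M_{\beta+1}$.
\end{itemize}
The assumption $\lambda\geq\aleph_3$ keeps the models of size $\lambda$ at limit stages. Let $\Sigma$ be the stationary set of limit points of $D$ of cofinality $\omega_3$.
For $\delta\in\Sigma$, the model $M_\delta$ is good.

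\begin{claim} \label{local-claim}
For each $\delta\in\Sigma$ there is a successor ordinal $\beta<\delta$ such that, for all $T\in M_0$ with $T\sub\omega_2\times\omega$ and $|T|\leq\aleph_1$,
\[ R^\delta\re T\in M_\delta\ \Longrightarrow\ R^\delta\re T\in M_\beta. \]
\end{claim}

\begin{proof}
Write $R=R^\delta$. Fix a countable $S\sub\omega_2\times\omega$ in $M_0$, and let $X=\{R\re T:T\in M_0,\ T\sub S\}$.
Call a limit ordinal $\xi$ {\em stable} if $X\cap M_\xi\sub M_\alpha$ for some $\alpha<\xi$.

We show that every $\xi\in D$ of cofinality $\omega_1$ is stable. By (C), there is an increasing sequence $(c_j:j<\omega_1)$, cofinal in $\xi$,
whose proper initial segments belong to $M_\xi$. If $\xi$ is not stable, choose $T_j\sub S$ in $M_0$ with $R\re T_j\in M_\xi\sem M_{c_j}$.
Write $R\re T_j=b_{c_{k_j}}(\zeta_j)$, where $k_j<\omega_1$ and $\zeta_j<\lambda$. By Corollary~\ref{subset-cor} (i), there is an uncountable $J\sub\omega_1$ with
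$((T_j,k_j,\zeta_j):j\in J)\in M_0$. Since $S$ is countable, there is $j_0<\omega_1$ such that $T^*=\bigcup_{j\in J}T_j$ equals $\bigcup_{j\in J\cap j_0}T_j$. Now
\[ R\re T^*=\bigcup\{b_{c_{k_j}}(\zeta_j):j\in J\cap j_0\} \]
is definable from elements of $M_0$, a proper initial segment of $(c_j:j<\omega_1)$, and a proper initial segment of $(b_\alpha:\alpha<\xi)$.
So it lies in $M_\xi$, and hence in $M_{c_j}$ for some $j\in J$. But then $R\re T_j\in M_{c_j}$, a contradiction.

If $\delta$ were not stable, then club many $\xi<\delta$ would not be stable either. One of them would lie in $D$ and have cofinality $\omega_1$.
Thus $\delta$ is stable, with some bound $\alpha_S<\delta$. In $M_0$ there is a cofinal family of $\aleph_2$ many countable sets $S\sub\omega_2\times\omega$.
As $\cf(\delta)=\omega_3$, some successor $\beta<\delta$ is above all the corresponding $\alpha_S$. This $\beta$ works for countable $T$.

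Finally let $|T|=\aleph_1$ and $R\re T\in M_\delta$. In $M_0$, write $T$ as a strictly increasing union of countable sets $T_j$, $j<\omega_1$.
All $R\re T_j$ are in $M_\delta$, and so in $M_\beta$. By Corollary~\ref{subset-cor} (i), uncountably many of them form a set in $M_\beta$. Its union is $R\re T$.
\end{proof}

By Fodor's lemma, there is an increasing sequence $(\delta_\nu:\nu<\omega_1)$ in $\Sigma$ for which the claim gives the same $\beta$. Put
\[ M=M_\beta,\qquad N_\nu=M_{\delta_\nu},\qquad R_\nu=R^{\delta_\nu},\qquad r_{\nu,i}=R_\nu(i,\cdot)\in2^\omega. \]
Thus $M\sub N_\nu$, and $R_\rho\in N_\nu$ for $\rho<\nu$. The functions $R_\nu$ are independent in the following sense. All sums are taken modulo $2$.

\begin{claim} \label{sum-claim}
Let $T$ be as in Claim~\ref{local-claim}, and let $F\sub\omega_1$ be finite. If $\sum_{\nu\in F}R_\nu\re T\in M$, then $R_\nu\re T\in M$ for all $\nu\in F$.
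\end{claim}

\begin{proof}
Use induction on $|F|$, and let $\nu=\max F$. The sum and all its other terms belong to $N_\nu$. Hence $R_\nu\re T\in N_\nu$, and
$R_\nu\re T\in M$ by Claim~\ref{local-claim}. So the sum over $F\sem\{\nu\}$ is in $M$ too.
\end{proof}

We now build a free sequence each of whose members takes one bit from each $R_\rho$, with $\rho$ ranging over a fixed countable set.

\begin{claim} \label{free-claim}
There are $p\in\omega$, an infinite $\nu<\omega_1$ and an uncountable $H\sub\omega_2$ such that, letting $y_i=(r_{\rho,i}(p):\rho<\nu)$,
the sequence $(y_i:i\in I)$ is free over $M$ whenever $I\sub H$ and $I\in M$.
\end{claim}

\begin{proof}
For each $\nu<\omega_1$, fix a sequence $(Q^\nu_k:k\in\omega)\in N_\nu$ of functions $\omega_2\times\omega\to 2$ in which all $R_\rho$, $\rho<\nu$, occur,
say $R_\rho=Q^\nu_{v(\rho,\nu)}$. For $j<\omega_2$, let $Z_j$ be the array consisting of $v$ and $(r_{\nu,i}:\nu<\omega_1,\ i<j)$.
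Its domain is in $M_0$ and has size $\aleph_1$. Because $v$ is part of $Z_j$,
\begin{equation} \label{earlier}
 (r_{\rho,i}:\rho<\nu)\in N_\nu\la Z_j\ra\quad\mbox{for all }\nu<\omega_1\mbox{ and } i,j<\omega_2 .
\end{equation}

Fix $j$. The domain of $Z_j$ is an increasing union of $\aleph_1$ many countable sets $S\in M_0$, and $N_\nu\la Z_j\ra$ is the union of the
corresponding sets $N_\nu\la Z_j\re S\ra$. By Lemma~\ref{code-lem}, each of these contains $r_{\nu,i}$ for only countably many $i$.
So there is $i$ with $j\leq i<\omega_2$ such that $r_{\nu,i}\notin N_\nu\la Z_j\ra$ for all $\nu<\omega_1$.
By~(\ref{earlier}) and $M\sub N_\nu$, the sequence $(r_{\nu,i}:\nu<\omega_1)$ is then free over $(M,Z_j)$. Corollary~\ref{slice-cor} gives $p$ and $\nu$ with
\[ (r_{\rho,i}(p):\rho<\nu)\notin M\la Z_j\ra. \]
Necessarily $\nu$ is infinite.

Repeat this $\omega_2$ times, always taking $j$ above all ordinals $i$ chosen before. There are only $\aleph_1$ many pairs $(p,\nu)$,
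so one pair occurs for an uncountable set $H$ of chosen ordinals. For each $i\in H$ there is then $j$ with $H\cap i\sub j$ and $y_i\notin M\la Z_j\ra$.
If $I\sub H$ is in $M$, we have $M\la(y_{i'}:i'\in I\cap i)\ra\sub M\la Z_j\ra$, and freeness follows.
\end{proof}

Fix such $p$, $\nu$, $H$ and $y_i$. The next claim supplies the coding which, in Corollary~\ref{Q-cor}, came from the Q-set.

\begin{mainclaim}
There are an uncountable $I\sub H$ in $M$ and a real $w$ such that $y_i\in M\la w\ra$ for all $i\in I$.
\end{mainclaim}

\begin{proof}
Let $(\rho_k:k\in\omega)\in M_0$ be a one-to-one enumeration of $\nu$. For $i\in H$, apply Corollary~\ref{subset-cor} (ii) in $M_0$
to the partial sums of $y_i$. This gives an infinite $B_i\sub\omega$ in $M_0$ and $\eps_i\in2$ such that
\[ \sum_{k<m}R_{\rho_k}(i,p)=\eps_i\quad\mbox{for all } m\in B_i. \]
By Corollary~\ref{subset-cor} (i), there is $I\sub H$ of size $\aleph_1$ with $((B_i,\eps_i):i\in I)\in M_0$. For $m\in\omega$, let
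\[ T_m=\{(i,p):i\in I,\ m\in B_i\}\in M_0. \]
Then $\sum_{k<m}R_{\rho_k}\re T_m$ is the function $(i,p)\mapsto\eps_i$ on $T_m$, which belongs to $M_0$. By Claim~\ref{sum-claim},
\[ R_{\rho_k}\re T_m\in M\quad\mbox{for all } k<m<\omega. \]
These are countably many functions. So there are a sequence $(g_l:l\in\omega)\in M$ of functions $\omega_2\times\omega\to2$ and a real
$w:\omega\times\omega\to\omega$ such that $g_{w(k,m)}$ extends $R_{\rho_k}\re T_m$ for all $k<m$.

Let $i\in I$. For $k\in\omega$, let $m_k$ be the least element of $B_i$ above $k$. Then $(i,p)\in T_{m_k}$, and so
\[ y_i(\rho_k)=R_{\rho_k}(i,p)=g_{w(k,m_k)}(i,p). \]
This exhibits $y_i$ as the value at $w$ of a continuous function from $M$.
\end{proof}

By Claim~\ref{free-claim}, the sequence $(y_i:i\in I)$ is free over $M$. The main claim therefore contradicts Lemma~\ref{code-lem}, and the main lemma is proved.
\end{proof}

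Now let $n$ and $\lambda$ be as in the Theorem, and let $1\leq m\leq n$. By (B) we have $\uu(\omega_m)\leq\lambda$. Also
$\cof([\lambda]^{\aleph_m})=\lambda$, because $\cof([\omega_n]^{\aleph_m})\leq\aleph_n$. So the results above apply with $\kappa=\omega_m$.
Corollary~\ref{Q-cor} or Main Lemma~\ref{main-lem} gives $2^{\aleph_0}\leq\lambda$, and $n$ applications of Lemma~\ref{step-lem} give $2^{\aleph_n}\leq\lambda$.
This proves the Theorem. For the Corollary stated in the Introduction, take $\lambda=\uu(\omega_n)$. The Theorem applies unless $\lambda=\aleph_2$ and there is no Q-set.
In that case $n=1$, and the Theorem with $\lambda=\aleph_3$ gives $2^{\aleph_1}\leq\aleph_3$. If $2^{\aleph_1}=\aleph_3$, then $\cc=\aleph_3$ by Lemma~\ref{step-lem}. \hfill$\Box$


\end{document}
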